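# The Kähler cone of a non-Archimedean analytic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a proper analytic space over an algebraically closed non-Archimedean field of characteristic zero, admitting a formal model with projective special fiber. Line bundles on the special fibers of its models define $(1,1)$-classes on $X$, which need not come from line bundles on $X$. We show that the Kähler classes, *i.e.* those which are ample on some model, are characterized by their degrees on the closed analytic subsets of $X$. This is the non-Archimedean analogue of the theorem of Demailly and Păun. The proof rests on two results which hold in any characteristic: a transcendental Morse inequality, and an analyticity theorem for Lelong numbers.

## 1. Introduction

By the criterion of Nakai and Moishezon, ampleness on a projective variety can be read off from the degrees of subvarieties. The classical proof works by producing global sections. Demailly and Păun [DP04] discovered that the criterion survives on a compact Kähler manifold, where there may be no line bundles to work with: the Kähler cone is a connected component of the set of real $(1,1)$-classes of positive degree on all analytic subvarieties. In this paper, we prove the corresponding theorem in non-Archimedean geometry.

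Throughout, $K$ is an algebraically closed, complete, non-trivially valued non-Archimedean field, and $X$ is a reduced proper strictly $K$-analytic space. We call $X$ *Kähler* if it has a formal model $\mathscr X$ with projective special fiber $\mathscr X_s$. The idea of defining Kähler structures by positivity on special fibers is due to Kontsevich and Tschinkel [KT02], see also [Yu18, Li20]. For example, the generic fiber of any formal deformation of a smooth projective variety is Kähler, whether or not it is algebraic.

In analogy with [BFJ16], a *form* on $X$ is an element of $\varinjlim_{\mathscr X}N^1(\mathscr X_s)_{\mathbb Q}$. A vertical $\mathbb Q$-Cartier divisor on a model gives a *model function* $\varphi$ on $X$ and a form $dd^c\varphi$. We set
$$H^{1,1}(X):=\big(\{\text{forms}\}/dd^c\{\text{model functions}\}\big)\otimes\mathbb R .$$
A class is *Kähler* if it is a positive linear combination of classes of ample line bundles on special fibers. It is *nef* if its sum with every Kähler class is Kähler. Intersection theory on special fibers gives a degree $\alpha^d\cdot Y$ for every *subvariety* $Y$, by which we mean an irreducible closed analytic subset of dimension $d\ge1$. We refer to Section 2 for details.

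Our main result is the following.

**Theorem 1.1.** *Assume that $K$ has characteristic zero. Let $X$ be a Kähler space over $K$ with a Kähler class $\omega$. For $\alpha\in H^{1,1}(X)$, the following are equivalent:*

1. *$\alpha$ is Kähler;*
2. *$\alpha$ is nef and $\alpha^{\dim Y}\cdot Y>0$ for every subvariety $Y$ of $X$;*
3. *$(\alpha+t\omega)^{\dim Y}\cdot Y>0$ for every subvariety $Y$ of $X$ and every $t\ge0$.*

*Moreover, $\alpha$ is nef if and only if $\alpha\cdot\kappa^{\dim Y-1}\cdot Y\ge0$ for all subvarieties $Y$ and all Kähler classes $\kappa$.*

The residue characteristic is arbitrary, and $X$ may be singular. For a normal projective variety, $H^{1,1}(X)$ is the real Néron–Severi space (see [BJ23, §1.3]), and one recovers the criterion of Campana and Peternell [CP90]. To our knowledge, no such criterion was known for non-algebraic spaces. The point is that only subvarieties of the *generic* fiber occur. A line bundle on $\mathscr X_s$ may be negative on many curves, but this can be repaired by a change of model unless a subvariety of $X$ prevents it.

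For instance, let $X$ be the generic fiber of a formal deformation of a K3 surface $X_0$, and assume that $X$ contains no curve. Then every line bundle in the positive cone of $X_0$ becomes ample after pulling back to a suitable model and adding a vertical $\mathbb Q$-divisor. Theorem 1.1 is proved in Section 6.

To describe the two main steps, we need a substitute for positive currents. Given a form $\theta$, we call a model function $\psi\ge0$ *$\theta$-admissible* if $\theta+dd^c\psi\ge0$ on $\{\psi>0\}$. The basic example is $\max(\log|s|+M,0)$, where $s$ is a section of a metrized line bundle with curvature $\theta$. We say that the class of $\theta$ is

- *pseudoeffective* if there are admissible functions with arbitrarily large maximum;
- *nef outside $Z\subset X$* if, for each $x\notin Z$, there are admissible functions with arbitrarily large value at $x$.

A class is *big* if it is the sum of a pseudoeffective rational class and a Kähler class.

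**Theorem 1.2.** *Let $X$ be a smooth connected Kähler space of dimension $n\ge1$ over $K$. If $\alpha,\beta$ are nef classes with $\alpha^n>n\,\alpha^{n-1}\cdot\beta$, then $\alpha-\beta$ is big.*

For compact Kähler manifolds, this is the qualitative part of the transcendental Morse inequality conjectured in [BDPP13], and it is due to Popovici [Pop16]. The accompanying lower bound for the volume, which we do not consider here, was obtained by Witt Nyström [WN19] in the projective case and by Tosatti [Tos26] in general.

**Theorem 1.3.** *Let $X$ be as in Theorem 1.2. Every big class is the sum of a Kähler class and a rational class which is nef outside a nowhere dense closed analytic subset.*

This replaces the regularization theorem of Demailly [Dem92]. We deduce it from an analogue of Siu's theorem [Siu74] on Lelong numbers, see Theorem 5.4. Theorems 1.2 and 1.3 hold in any characteristic. In Theorem 1.1, the characteristic is used only for resolution of singularities.

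Our starting point is the differentiability of non-Archimedean volumes proved by Boucksom, Gubler and Martin [BGM22, BGM21], and the orthogonality property which it implies. Volumes are defined by global sections, so they are not available for a general class. However, orthogonality can be localized, and in Section 3 we transfer it from projective varieties to smooth Kähler spaces. For a local theory of plurisubharmonic functions on algebraic varieties, see [Wu26].

In Section 4, we use an idea from [WN19], which is to apply orthogonality to an obstacle with a truncated logarithmic pole along an ample divisor. Our space may have no divisors. But an ample divisor of $\mathscr X_s$ lifts to a fixed finite order, and this suffices to raise any admissible function by a definite amount. Iteration then gives Theorem 1.2. In Section 5, the role of $L^2$-estimates is played by the uniform bound for symbolic powers of Ein–Lazarsfeld–Smith, Hochster–Huneke and Ma–Schwede. The final induction on the dimension follows the plan of [DP04], see also [CT16].

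### Notations and conventions

The valuation ring of $K$ is $K^\circ$, with maximal ideal $K^{\circ\circ}$ and residue field $\tilde K$. Replacing $|\cdot|$ by a power, we assume $\mathbb Q\subset\log|K^\times|$. Constants viewed as model functions are taken in $\log|K^\times|$. Analytic spaces are in the sense of Berkovich, and affinoid domains are strict. We write $\theta_\varphi:=\theta+dd^c\varphi$. For $z=(z_1,\dots,z_N)$, we set $\|z\|:=\max|z_i|$. For $h\in K\langle z\rangle$, the Gauss norm is $\|h\|$. The divided derivatives $\partial^\gamma$ are defined by $h(z+t)=\sum_\gamma\partial^\gamma h(z)\,t^\gamma$.

## 2. Preliminaries

In this section, $X$ is a Kähler space over $K$. We collect what we need about forms, their local potentials and Monge–Ampère measures. For formal models, we refer to [Bos14, Tem00].

### Models and forms

**2.1.** A *model* of $X$ is an admissible formal $K^\circ$-scheme $\mathscr X$ with generic fiber $X$. Its special fiber is proper over $\tilde K$. The reduction map $\operatorname{red}:X\to\mathscr X_s$ is surjective, and preimages of closed sets are open. The admissible blow-ups of a given model are cofinal among all models, and so are the models with reduced special fiber.

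A vertical Cartier divisor $D$ defines $\varphi_D:=-\log|1|_{\mathcal O(D)}$, and $dd^c\varphi_D$ is the class of $\mathcal O(D)|_{\mathscr X_s}$. Model functions are the rational multiples of such functions. They form a dense $\mathbb Q$-subspace of $C^0(X)$ which is stable under $\max$, and being a model function is a local property [Gub98, §7], [GM19, §2]. In particular, there are model cut-off functions.

For any fixed $\mathscr X$, the space of model functions is spanned by the functions $\log|\mathfrak a|$, where $\mathfrak a$ is a coherent open ideal on $\mathscr X$. Hence model functions extend from reduced closed subspaces to $X$.

**2.2.** For a form $\theta$ and $x\in X$, let $\theta(x)$ be the restriction of $\theta$ to the closure of $\operatorname{red}(x)$, considered up to pull-back to higher models. We say that $\theta\ge0$ (resp. $\theta=0$) *at $x$* if $\theta(x)$ is nef (resp. numerically trivial). The form is *semipositive* if $\theta\ge0$ at every point, which means that it is nef on the special fiber. A model function $\varphi$ is *$\theta$-psh* where $\theta_\varphi\geq0$, and *psh* where $dd^c\varphi\ge0$.

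If $V$ is an affinoid neighbourhood of $x$, then the closure of $\operatorname{red}(x)$ in any model of $V$ is proper, and $(dd^c\varphi)(x)$ can be computed there. Thus it depends only on the germ of $(X,\varphi)$ at $x$, see [GJR21, §§6–7].

The maximum of two functions which are $\theta$-psh at $x$ is $\theta$-psh at $x$. Indeed, $\max(\varphi_{D_1},\varphi_{D_2})=\varphi_D$ on a suitable model, where $D-D_1$ and $D-D_2$ are effective and disjoint.

**2.3.** If $\omega$ is ample on $\mathscr X_s$ and $D$ is the exceptional divisor of an admissible blow-up, then $\omega-\eta D$ is ample on the new special fiber for small rational $\eta>0$. It follows that:

- the sum of a Kähler class and the class of a semipositive form is Kähler;
- the Kähler cone is open in every finite-dimensional subspace of $H^{1,1}(X)$;
- a rational Kähler class is represented by an ample form on a single model;
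- nef classes pull back to nef classes under morphisms of Kähler spaces.

Also, any finite set of model functions is $\omega$-psh for some semipositive form $\omega$.

The $\theta$-admissible functions are stable under $\max$, and they remain admissible if a semipositive form is added to $\theta$. If $\psi$ is $\theta$-admissible and $f\ge0$ is a model function, then $\max(\psi-f,0)$ is $\theta_f$-admissible. Hence the notions defined before Theorem 1.2 depend only on the class of $\theta$.

### Local potentials and charts

The following lemma attaches a truncated function $\log|s|$ to a section which exists only on the special fiber.

**Lemma 2.4.** *Let $\beta$ be the form of a very ample line bundle $\mathcal H$ on $\mathscr X_s$. There is $b>0$ in $\log|K^\times|$ such that every $s\in H^0(\mathscr X_s,\mathcal H)$ gives a model function $\rho$ with the following properties:*

- *(a) $-b\le\rho\le0$, and $\rho(x)<0$ if and only if $s$ vanishes at $\operatorname{red}(x)$;*
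- *(b) $\beta_\rho$ is semipositive;*
- *(c) $\beta_\rho=0$ on $\{\rho>-b\}$.*

*Proof.* Choose a finite affine cover trivializing $\mathcal H$, and lift the transition functions to units $g_{ij}$ on $\mathscr X$. Lift also the local expressions of a basis of $H^0(\mathscr X_s,\mathcal H)$. There is a non-zero $\varpi\in K^{\circ\circ}$ such that these finitely many lifts satisfy $s_i\equiv g_{ij}s_j \pmod{\varpi^2}$. By linearity, every section $s$ has lifts $s_i$ with this property.

The ideals $(s_i,\varpi)$ glue to an ideal $\mathfrak a$. We set $\rho:=\log|\mathfrak a|$ and $b:=-\log|\varpi|$, so that (a) is clear.

Let $D$ be the exceptional divisor of the blow-up of $\mathfrak a$, with local equation $e$. As $s_i/e\equiv g_{ij}s_j/e\pmod\varpi$, the $s_i/e$ define a section $\sigma$ of $\mathcal H(-D)$ on the special fiber. The $\varpi/e$ define a section $\tau$ of $\mathcal O(-D)$, and $\sigma,\tau$ have no common zero. On each curve, one of $\mathcal H(-D)$ and $\mathcal O(-D)$ therefore has non-negative degree. Since $\mathcal H$ is nef, this proves (b). If $\rho(x)>-b$, then $\tau$ vanishes on the closure of $\operatorname{red}(x)$. Hence $\sigma$ trivializes $\mathcal H(-D)$ there, proving (c). ∎

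Every form is a $\mathbb Q$-linear combination of such forms $\beta$. Hence every form $\theta$ has a *potential* near any point, *i.e.* there is a model function $p$ on $X$ with $\theta-dd^cp=0$ on a neighbourhood of this point.

**2.5.** Assume that $X$ is smooth. A *chart* is an affinoid domain $V\subset X$ together with an isomorphism
$$V\simeq W^{\rm an}\cap\{\|z\|\le1\},$$
defined on a neighbourhood of $V$, where $W\subset\mathbb A^N$ is a smooth closed algebraic subvariety. We put $V^\circ:=V\cap\{\|z\|<1\}$.

Every point lies in $V^\circ$ for arbitrarily small charts $V$. Indeed, smooth spaces are locally algebraic [Elk73, Théorème 7]. The topology of an analytified affine variety is generated by conditions $|f|<|a|$ and $|f|>|a|$, so it is enough to localize and to include the functions $f/a$, resp. $a/f$, among suitably scaled coordinates. We always choose charts inside open sets on which the forms under consideration have potentials.

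A *Fubini–Study function* on $V$ is a function $\frac1m\log\max_j|f_j|$, for finitely many $f_j\in\mathcal O(V)$ without common zero. It is a model function on $V$ and is psh on $V^\circ$.

**Lemma 2.6.** *A model function $w$ which is psh at all points of a chart $V$ is a uniform limit on $V$ of Fubini–Study functions.*

*Proof.* We have $w=\varphi_D$ for a vertical $\mathbb Q$-divisor $D$ on an admissible blow-up of $\operatorname{Spf}\mathcal O(V)^\circ$, with exceptional divisor $D'$. By assumption, $D$ is non-negative on the proper curves of the special fiber. Hence $D-\eta D'$ is ample for rational $\eta>0$, and some multiple $m(D-\eta D')$ is generated by finitely many global sections $f_j$. This means that $w-\eta\varphi_{D'}=\frac1m\log\max_j|f_j|$. ∎

### Monge–Ampère measures and energy

If $X$ has pure dimension $n$ and $\theta_1,\dots,\theta_n$ are determined on a model with reduced special fiber, we define
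$$\theta_1\wedge\dots\wedge\theta_n:=\sum_C(\theta_1\cdots\theta_n\cdot C)\,\delta_{\xi_C}.$$
Here $C$ ranges over the irreducible components of the special fiber, and $\xi_C$ is the point reducing to the generic point of $C$. By the projection formula, the mass at $x$ depends only on $\theta_1(x),\dots,\theta_n(x)$. The measure is therefore local. For model metrics on a projective variety, it is the Chambert-Loir measure [BGM21, §2.4].

**Proposition 2.7.** *Let $X$ be smooth of pure dimension $n\geq1$, and let $\Theta$ be a product of $n-1$ forms.*

- *(a) We have $\int f\,dd^cg\wedge\Theta=\int g\,dd^cf\wedge\Theta$ for all model functions $f,g$. In particular, the total mass of $\theta_1\wedge\dots\wedge\theta_n$ depends only on the classes of the $\theta_i$.*
- *(b) If the factors of $\Theta$ are semipositive and $u,v$ are $\theta$-psh model functions, then*
$$\int_{\{u<v\}}\theta_v\wedge\Theta\le\int_{\{u<v\}}\theta_u\wedge\Theta .$$

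*Proof.* For (a), we may assume $f\ge0$. Choose model functions $\chi_i\ge0$ with $\sum\chi_i\geq f$, each supported in $V^\circ$ for some chart $V$. Then $f$ is the sum of the functions
$$\min(f,\chi_1+\dots+\chi_i)-\min(f,\chi_1+\dots+\chi_{i-1}),$$
so we may assume that $f$ is supported in one $V^\circ$. We cut off $g$ and the potentials of the factors of $\Theta$ outside a neighbourhood of the support of $f$. Both integrals can then be computed on the projective closure of $W$, where the identity is known [BGM21, §2.4].

For (b), let $\eta>0$ be rational and put $w:=\max(u,v-\eta)$. The measure $\theta_w\wedge\Theta$ is positive. It agrees with $\theta_v\wedge\Theta$ on $\{u<v-\eta\}$ and with $\theta_u\wedge\Theta$ on $\{u>v-\eta\}$. Comparing total masses gives
$$\int_{\{u<v-\eta\}}\theta_v\wedge\Theta\le\int_{\{u\le v-\eta\}}\theta_u\wedge\Theta,$$
and we let $\eta\to0$. ∎

For a semipositive form $\theta$, the *energy* of a $\theta$-psh model function is $\mathrm E(\varphi):=\frac1{n+1}\sum_{j=0}^n\int\varphi\,\theta_\varphi^j\wedge\theta^{n-j}$. It follows formally from (a) that
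$$\mathrm E(\varphi')-\mathrm E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int(\varphi'-\varphi)\,\theta_{\varphi'}^j\wedge\theta_\varphi^{n-j}.\tag{2.1}$$

For a subvariety $Y$ of dimension $d$, the *degree* $\theta_1\cdots\theta_d\cdot Y$ is the total mass of the product of the restricted forms. The points carrying mass lie in no nowhere dense analytic subset of $Y$, so the degree is unchanged by a resolution of singularities. In characteristic zero, it thus depends only on the classes, by (a) and 6.1 below.

## 3. Orthogonality property

In Sections 3–5, $X$ is a smooth connected Kähler space of dimension $n\ge1$, and the characteristic of $K$ is arbitrary.

In [BGM21, §6], orthogonality is proved when the semipositive envelope is continuous. We use the following unconditional version, which Boucksom and Jonsson [BJ23, §2] deduce from [BE21, BGM22].

**Theorem 3.1** (Boucksom–Jonsson). *Let $L$ be an ample line bundle on an $n$-dimensional projective variety over $K$, let $\phi$ be a model metric on $L$ and let $\eta>0$. There is a semipositive model metric $\phi_0<\phi$ such that*
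$$\int(\phi-\phi')\,(dd^c\phi')^n\le\eta$$
*for all semipositive model metrics $\phi'$ with $\phi_0\le\phi'<\phi$.*

Real coefficients are allowed in [BJ23]. This makes no difference, as $L$ is ample and $\phi_0$ may be replaced by a slightly larger metric.

**Lemma 3.2.** *Let $\varphi$ be a $\theta$-psh model function on $X$, and let $h\ge0$ be a model function supported in $V^\circ$ for a chart $V$. For every $\eta>0$, there is a $\theta$-psh model function $\varphi'$ with*
$$\varphi\le\varphi'\le\varphi+h\qquad\text{and}\qquad\int(\varphi+h-\varphi')\,\theta_{\varphi'}^n\le\eta .$$

*Proof.* Let $p$ be a potential of $\theta$, and put $w:=\varphi+p$. Choose $R<1$ in $|K^\times|$ such that $\|z\|<R$ on the support of $h$. For a large integer $a$, the function $\ell:=a\log(\|z\|/R)$ is smaller than $w$ on this support and larger than $w$ on $V\cap\{\|z\|=1\}$. The function equal to $\max(w,\ell)$ on $V$ and to $\ell$ elsewhere defines a semipositive model metric $\tilde w$ on $\mathcal O(a)$ over the projective closure of $W$.

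We apply Theorem 3.1 to $\phi:=\tilde w+h$. Choose a rational $\delta>0$ with $\phi_0+\delta<\phi$, and put $\phi':=\max(\phi_0+\delta,\tilde w)$. Then $\tilde w\le\phi'\le\phi$. Since $\phi_0\le\phi'-\delta<\phi$, we have $\int(\phi-\phi')(dd^c\phi')^n\le\eta$. The function $\phi'-\tilde w$ vanishes outside the support of $h$, so it extends by zero to $X$. By locality, $\varphi':=\varphi+\phi'-\tilde w$ has the required properties. ∎

**Theorem 3.3.** *Let $\theta$ be a semipositive form and let $f$ be a model function on $X$. For every $\eta>0$, there is a $\theta$-psh model function $\varphi\le f$ with $\int(f-\varphi)\,\theta_\varphi^n\le\eta$.*

*Proof.* Fix a constant $c\le f$, and let $\mathcal P$ be the set of $\theta$-psh model functions between $c$ and $f$. The energy is bounded on $\mathcal P$. Choose finitely many model functions $\chi_i\ge0$, each supported in some $V_i^\circ$, with $\max_i\chi_i\ge f-c$. Let $\omega$ be a semipositive form such that $f$ and all $\chi_i$ are $\omega$-psh.

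For rational $t\in(0,1]$, pick $\varphi\in\mathcal P$ with $\mathrm E(\varphi)\ge\sup_{\mathcal P}\mathrm E-t^2$. Fix $i$ and put
$$h_i:=\min(f-\varphi,\chi_i)=(f+\chi_i)-\max(\varphi+\chi_i,f).$$
This is a difference of two $(\theta+2\omega)$-psh functions. Lemma 3.2, applied to $th_i$ with error $t^2$, gives a function $\varphi'\in\mathcal P$. By (2.1),
$$(n+1)t^2\ \ge\int(\varphi'-\varphi)\,\theta_{\varphi'}^n\ \ge\ t\int h_i\,\theta_{\varphi'}^n-t^2 .$$
On the other hand, Proposition 2.7(a) yields
$$\int h_i\,(\theta_{\varphi'}^n-\theta_\varphi^n)=\sum_{j=0}^{n-1}\int(\varphi'-\varphi)\,dd^ch_i\wedge\theta_{\varphi'}^j\wedge\theta_\varphi^{n-1-j}.$$
We have $0\le\varphi'-\varphi\le t\max\chi_i$, and each measure on the right has total variation at most $2(\theta+2\omega)\cdot\theta^{n-1}$. Hence $\int h_i\,\theta_\varphi^n\le Ct$ with $C$ independent of $t$ and $\varphi$. Since $f-\varphi\le\sum_ih_i$, the claim follows for small $t$. ∎

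## 4. The transcendental Morse inequality

In this section, we prove Theorem 1.2. We first treat rational classes.

**Proposition 4.1.** *Let $\alpha$ be a semipositive form, and let $\beta$ be a form which is ample on the special fiber of a model $\mathscr X$. If $\alpha^n>n\,\alpha^{n-1}\cdot\beta$, then $\alpha-\beta$ is pseudoeffective.*

*Proof.* After scaling both forms, $\beta$ is given by a very ample line bundle. Let $b$ be as in Lemma 2.4. We fix a rational $\eta>0$ such that
$$c:=\alpha^n-n(1+\eta)\,\alpha^{n-1}\cdot\beta>0,$$
and we set $\delta:=\eta b/3$. Let $\mathcal A$ be the set of $(\alpha-\beta)$-admissible functions which are also $\alpha$-psh. It contains $0$. We claim that for every $\psi\in\mathcal A$, there is $\psi'\in\mathcal A$ with
$$\mathrm E(\psi')\ge\mathrm E(\psi)+\frac{\delta c}{3(n+1)},\tag{4.1}$$
where the energy is taken with respect to $\alpha$. As $\mathrm E(\psi)\le(\alpha^n)\max\psi$, this implies the proposition.

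*Choice of the pole.* Choose $q\ge3n\alpha^n/c$ general sections of the very ample bundle, so that any $n+1$ of them have no common zero on $\mathscr X_s$. Each point of $X$ lies in at most $n$ of the corresponding sets $\{\rho<0\}$. Hence one of the functions $\rho$ from Lemma 2.4 satisfies
$$\int_{\{\rho<0\}}\alpha_\psi^n\le c/3.\tag{4.2}$$
We put $g:=\psi+(1+\eta)\rho$. By Theorem 3.3, there is an $\alpha$-psh model function $\varphi\le g$ with $\int(g-\varphi)\alpha_\varphi^n\le\delta c/3$. The set $A:=\{g<\varphi+\delta\}$ then has $\alpha_\varphi^n$-mass at least $\alpha^n-c/3$.

*The mass of $A$.* Let $I_j:=\int_A\alpha_\varphi^j\wedge\alpha_\psi^{n-j}$. Both $g$ and $\varphi+\delta$ are $(\alpha+(1+\eta)\beta)$-psh. Proposition 2.7(b), with $\Theta=\alpha_\varphi^j\wedge\alpha_\psi^{n-1-j}$, gives
$$I_{j+1}\le\int_A\big(\alpha_\varphi+(1+\eta)\beta\big)\wedge\Theta\le\int_A\big(\alpha_\psi+(1+\eta)\beta_\rho\big)\wedge\Theta\le I_j+(1+\eta)\,\alpha^{n-1}\cdot\beta .$$
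Since $I_n\ge\alpha^n-c/3$, we get $I_0\ge2c/3$. Together with (4.2), this shows
$$\int_{A\cap\{\rho=0\}}\alpha_\psi^n\ge c/3.\tag{4.3}$$

*The new function.* We define
$$v:=\varphi-\rho+2\delta,\qquad\psi':=\max(\psi,v).$$
We have $v\le\psi+\eta\rho+2\delta$, and hence $v<\psi$ on $\{\rho=-b\}$. At any point where $v\ge\psi$, Lemma 2.4(c) therefore gives
$$\alpha-\beta+dd^cv=\alpha_\varphi-\beta_\rho=\alpha_\varphi\ge0 .$$
As $\beta\geq0$, it follows that $\psi'$ is $\alpha$-psh. It also follows that $\psi'$ is $(\alpha-\beta)$-psh on $\{\psi>0\}$. If $\psi(x)=0<\psi'(x)$, then $\psi'=v$ near $x$, so the same holds at $x$. Thus $\psi'\in\mathcal A$.

On $A\cap\{\rho=0\}$, we have $\psi'\geq v>\psi+\delta$. Now (4.1) follows from (4.3) and the term $j=0$ of (2.1), all the other terms being non-negative. ∎

*Proof of Theorem 1.2.* We work in a finite-dimensional rational subspace containing $\alpha$, $\beta$ and a Kähler class. There are rational Kähler classes $\alpha',\beta'$ arbitrarily close to $\alpha,\beta$ such that $(\alpha-\beta)-(\alpha'-\beta')$ is Kähler. If they are close enough, then $\alpha'-\beta'$ is pseudoeffective by Proposition 4.1. ∎

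## 5. Lelong numbers

In this section, we attach Lelong numbers to a pseudoeffective form and show that their upper level sets are analytic. Then we remove the small Lelong numbers at the cost of a small loss of positivity.

### Maxima over balls

Let $V$ be a chart. It is a closed subspace of the closed unit polydisc $\mathbb D^N$, with ideal $I$ generated by finitely many $g_i$ of norm at most $1$. We write $g=(g_i)$. For small $\varepsilon\in|K^\times|$, the tube
$$T:=\{z\in\mathbb D^N\mid\|g(z)\|\le\varepsilon\}$$
has an analytic retraction $\pi:T\to V$. Indeed, by smoothness, the map $I/I^2\to\Omega_{\mathbb D^N}|_V$ has a left inverse, say $dz_j\mapsto h_j$ with $h_j\in I$. Near $V$, the map $z\mapsto z':=z-h(z)$ satisfies $\|z'-z\|\le C\|g(z)\|$ and $\|g(z')\|\le C\|g(z)\|^2$. So its iterates converge uniformly on $T$ to a retraction. We fix $\varepsilon<1$, an element $e\in K$ with $|e|=\varepsilon$, and $\pi$.

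The tube is stable under translation by the polydisc of radius $\varepsilon$. Hence
$$\varepsilon^{|\gamma|}\sup_T|\partial^\gamma G|\le\sup_T|G|\qquad\text{for } G\in\mathcal O(T).\tag{5.1}$$
For $x\in V$ and $0<r\le\varepsilon$, consider the closed polydisc of radius $r$ around $x$, over the completed residue field $\mathscr H(x)$. Let $B(x,r)\subset V$ be its image under $\pi$. For a continuous function $w$ on $V$, we set
$$w(x,r):=\max_{B(x,r)}w .$$

**Lemma 5.1.**

- *(a) Let $w$ be a model function which is psh on $V$. Then $w(x,r)$ is non-decreasing and convex in $\log r$. For $r\in|K^\times|$ with $r<\varepsilon$, the function $w(\cdot,r)$ is a uniform limit of Fubini–Study functions.*
- *(b) The oscillation of a continuous function on $B(x,r)$ tends to $0$ with $r$, uniformly in $x$.*
- *(c) Let $V'$ be a second chart and let $\Sigma\subset V^\circ\cap V'^\circ$ be compact. There is $A\ge1$ such that $B(x,r)\subset B'(x,Ar)$ for all $x\in\Sigma$, once $r$ is small enough.*

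*Proof.* For $f\in\mathcal O(V)$, Taylor expansion gives
$$\max_{B(x,r)}|f|=\max_\gamma|\partial^\gamma(f\circ\pi)(x)|\,r^{|\gamma|}.\tag{5.2}$$
If $w$ is a Fubini–Study function, then only finitely many $\gamma$ matter for a given $r<\varepsilon$, by (5.1). This proves (a) in that case, and the general case follows from Lemma 2.6.

Let $N_r\subset V\times V$ be the compact set where $\|z\circ{\rm pr}_1-z\circ{\rm pr}_2\|\le r$. Applying (5.1) to the coordinates of $\pi$, we get
$${\rm pr}_2\big(N_r\cap{\rm pr}_1^{-1}(x)\big)\subset B(x,r)\subset{\rm pr}_2\big(N_{r/\varepsilon}\cap{\rm pr}_1^{-1}(x)\big).$$
The sets $N_r$ decrease to the diagonal, which proves (b). The coordinate differences of either chart generate the ideal of the diagonal. Their norms are therefore comparable on a neighbourhood of the diagonal copy of $\Sigma$, and (c) follows. ∎

### Two lemmas on interpolation

**Lemma 5.2.** *Let $S\subset(K^\circ)^N$ be finite, and let $J\subset K^\circ[z]$ be the ideal of polynomials vanishing on $S$. If $H\in K^\circ[z]$ vanishes to order at least $Nj$ at each point of $S$, then $H\in J^j$.*

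*Proof.* The coefficients of $H$ and the coordinates of the points of $S$ lie in a finitely generated subring $R_0\subset K^\circ$. By de Jong [dJ97, Corollary 5.15], $\operatorname{Spec}R_0$ has a regular alteration. As $K$ is algebraically closed, the valuative criterion lifts $\operatorname{Spec}K^\circ\to\operatorname{Spec}R_0$ to this alteration. Hence $R_0\subset R\subset K^\circ$ for a regular finitely generated ring $R$.

The ideal $Q:=\bigcap_{s\in S}(z_1-s_1,\dots,z_N-s_N)$ of $R[z]$ is radical, its minimal primes have height $N$, and $H$ lies in the symbolic power $Q^{(Nj)}$. For any such ideal in an excellent regular ring, we have $Q^{(Nj)}\subset Q^j$. This is [MS18, Theorem 7.4], the equicharacteristic case being due to [ELS01, HH02]. Since $Q\subset J$, we get the claim. ∎

The next lemma turns membership in a Zariski closure into an estimate. We will use the Hahn–Banach theorem for normed spaces of countable type. Over any complete field, it holds with an arbitrarily small loss in the norm [vR78, Chapter 3].

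**Lemma 5.3.** *Let $\Sigma\subset V^\circ$ and $x_0\in V^\circ$. Assume that every bounded analytic function on the open unit polydisc which vanishes on $\Sigma$ also vanishes at $x_0$. For $\delta\in(0,1)$, there are a finite set $F\subset\Sigma$, an integer $q$ and $\sigma\in(0,1]$ with the following property. Every neighbourhood of $F$ in $V$ contains a set $S$ of $q$ points of $V(K)$, at mutual distances at least $\sigma$, such that*
$$|h(x_0)|\le\delta\|h\|\qquad\text{for all } h\in K[z]\text{ vanishing on }S .$$

*Proof.* We write $\|h\|_F:=\max_F|h|$. In a first step, we find $F$ and $C\ge1$ such that
$$|h(x_0)|\le\max\big(C\|h\|_F,\ \delta\|h\|\big)\qquad\text{for all } h\in K[z].\tag{5.3}$$
Let $c_0$ be the Banach space of linear forms $\ell$ on $K[z]$ with $\ell(z^\gamma)\to0$. Its dual is the space of bounded analytic functions on the open unit polydisc. For $x\in V^\circ$, let $\Lambda_x\subset c_0$ consist of the forms bounded by a multiple of the seminorm $h\mapsto|h(x)|$. By Hahn–Banach, a bounded analytic function vanishes at $x$ if and only if it annihilates $\Lambda_x$. A second application of Hahn–Banach shows that $\Lambda_{x_0}$ is contained in the closure of $\sum_{x\in\Sigma}\Lambda_x$.

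Choose $d$ with $2\|z(x_0)\|^d\le\delta$. There are finitely many forms $\ell_i$ with $|\ell_i(h)|\le2|h(x_0)|$ for all $h$, and with $|h(x_0)|\le\max_i|\ell_i(h)|$ when $\deg h<d$. Splitting off the terms of degree at least $d$, we get
$$|h(x_0)|\le\max\big(\max_i|\ell_i(h)|,\ \delta\|h\|\big)$$
for all $h$. Approximating each $\ell_i$ up to $\delta$ by an element of $\sum_{x\in\Sigma}\Lambda_x$ gives (5.3).

In a second step, we construct $S$. Choose $R<1$ with $\|z\|<R$ on $F$, and increase $d$ so that $2CR^d\le\delta$. Let $P$ be the space of polynomials of degree less than $d$. Let $P_0\subset P$ be the kernel of $\|\cdot\|_F$, and let $q$ be its codimension. Fix $t<1$ with $t^{-3q}\le2$, and choose a basis $e_1,\dots,e_q$ of a complement of $P_0$ such that
$$\Big\|\sum a_ie_i\Big\|_F\ge t\max_i|a_i|\,\|e_i\|_F\qquad\text{for all } a_i\in K.$$
Let $\Omega$ be an open neighbourhood of $F$. After shrinking it, we have $\|z\|<R$ and $|e_i|\le t^{-1}\|e_i\|_F$ on $\Omega$. We may also assume that the $P_0$-component of every $h\in P$ with $\|h\|\le1$ is at most $R^d$ on $\Omega$.

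We choose $s_1,\dots,s_q\in\Omega\cap V(K)$ inductively such that
$$\big|\det(e_i(s_j))_{i,j\le l}\big|\ge t^{2l}\prod_{i\le l}\|e_i\|_F\qquad(1\le l\le q).$$
This is possible because $V(K)$ is dense, and because the determinant, as a function of $s_l$, is a combination of $e_1,\dots,e_l$ whose last coefficient is the previous determinant. For $l=q$, the determinant is a fixed polynomial which vanishes when two of the points coincide. So the mutual distances are bounded below by some $\sigma>0$ independent of $\Omega$.

Let $h$ vanish on $S:=\{s_1,\dots,s_q\}$, with $\|h\|\le1$. Write $h=h_0+\sum a_ie_i+h_1$, where $h_0\in P_0$ and $h_1$ has only terms of degree at least $d$. Then $|\sum a_ie_i|\le R^d$ on $S$, and Cramer's rule gives $|a_i|\|e_i\|_F\le t^{-3q}R^d$. Hence $\|h\|_F\le2R^d$, and we conclude by (5.3). ∎

### Analyticity of the upper level sets

We fix a pseudoeffective form $\theta$. For rational $M>0$, let $\mathcal F_M$ be the set of model functions $u$ with $-M\le u\le0$ which are $\theta$-psh on $\{u>-M\}$. Translating and truncating an admissible function, we see that every $\mathcal F_M$ contains a function with maximum at least $-1$. If $M'\ge M$ and $u\in\mathcal F_{M'}$, then $\max(u,-M)\in\mathcal F_M$.

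Given a chart $V$, we fix a potential $p$ of $\theta$ and a constant $C_0$ with $-C_0\le p<0$. For $u\in\mathcal F_M$, the function
$$w_u:=\max(u+p,-M)$$
is psh on $V$, because it is constant near every point where $u=-M$. We have $-M\le w_u\le0$ and $u-C_0\le w_u\le u$. For $x\in V^\circ$, we define the decreasing limit
$$\Phi(x,r):=\lim_{M\to\infty}\ \sup_{u\in\mathcal F_M}w_u(x,r)\in[-\infty,0].$$
It is convex in $\log r$, and so we may define the *Lelong number*
$$\nu(x):=\lim_{r\to0}\frac{\Phi(x,r)}{\log r}=\inf_{0<r<\varepsilon}\frac{\Phi(x,r)}{\log(r/\varepsilon)}\in[0,\infty].$$
By Lemma 5.1(c) and the bound on $w_u-u$, it does not depend on the chart.

**Theorem 5.4.** *For $\lambda>0$, the set $Z_\lambda:=\{\nu\ge\lambda\}$ is a nowhere dense closed analytic subset of $X$.*

*Proof.* Fix a chart $V$ and put $\Sigma:=Z_\lambda\cap V^\circ$. The common zeros in $V^\circ$ of the bounded analytic functions vanishing on $\Sigma$ form a closed analytic subset. To prove analyticity, it is therefore enough to show that every $x_0$ as in Lemma 5.3 lies in $\Sigma$.

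Assume that $\nu(x_0)<\lambda$. Choose $\lambda'>\nu(x_0)$ and $\tau>0$ with $\lambda'':=\lambda'+2\tau<\lambda$. There is $r_0<\varepsilon$ such that
$$\Phi(x_0,r_0)>\log c,\qquad\text{where } c:=(r_0/\varepsilon)^{\lambda'} .$$
We make the following choices in order. First, we pick $\delta\in(0,1)$ with
$$(\delta^{1/N}/\varepsilon)^\tau<c,\tag{5.4}$$
and we take $F,q,\sigma$ from Lemma 5.3. Next, we pick $r\in|K^\times|$ with
$$(\sigma^{-4q}\varepsilon^{-3}r)^\tau<c.\tag{5.5}$$
As $\nu\ge\lambda$ on the finite set $F$, there is $M$ such that
$$w_u(x,r)<\lambda''\log(r/\varepsilon)\tag{5.6}$$
for all $x\in F$ and all $u\in\mathcal F_M$. We then choose $u\in\mathcal F_M$ with $w_u(x_0,r_0)>\log c$. For this $u$, the inequality (5.6) defines an open neighbourhood of $F$, by Lemma 5.1(a). Finally, we take $S$ in this neighbourhood as in Lemma 5.3.

*Step 1: a function which is large at $x_0$ and almost vanishes to high order on $S$.* By Lemma 2.6, there are $m\ge1$ and $f\in\mathcal O(V)$ with $\frac1m\log|f|\le w_u$ and $\max_{B(x_0,r_0)}|f|>c^m$. Replacing $f$ by a power, we can make $m$ arbitrarily large. By (5.2), there is $\gamma$ with
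$$|\partial^\gamma(f\circ\pi)(x_0)|\,r_0^{|\gamma|}>c^m .$$
As $|f|\le1$, the estimate (5.1) forces $|\gamma|<\lambda'm$. The function $G:=e^{|\gamma|}\partial^\gamma(f\circ\pi)$ satisfies $\sup_T|G|\le1$ and $|G(x_0)|>c^m$.

Let $k:=\lceil\tau m\rceil$. We may assume $k\le2\tau m$. For $s\in S$ and $|\gamma'|<k$, we deduce from (5.2) and (5.6) that
$$|\partial^{\gamma'}G(s)|\le\varepsilon^{-|\gamma'|}(r/\varepsilon)^{\lambda''m-|\gamma|-|\gamma'|}\le\varepsilon^{-k}(r/\varepsilon)^{\tau m}.\tag{5.7}$$

*Step 2: extension to the polydisc.* By the open mapping theorem, we can write $G=\sum_\mu a_\mu\,(g/e)^\mu$ with $a_\mu\in K\langle z\rangle$ and $\|a_\mu\|\le C_1$, where $C_1\ge1$ depends only on $T$. Dropping the terms with $|\mu|\ge k$ does not change the derivatives of order less than $k$ along $V$. We approximate the remaining finite sum by a polynomial $G_1$, so closely that (5.7) and $|G_1(x_0)|>c^m$ still hold. We have $\|G_1\|\le C_1\varepsilon^{-k}$.

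*Step 3: exact vanishing.* For $s\in S$, a product of $q-1$ affine linear forms gives a polynomial $L_s$ with $\|L_s\|\le\sigma^{-q}$, equal to $1$ at $s$ and to $0$ on $S\setminus\{s\}$. The polynomial
$$P_s:=\sum_{j=k}^{2k}\binom{2k}{j}L_s^j(1-L_s)^{2k-j}$$
is divisible by $L_s^k$, and $1-P_s$ is divisible by $(1-L_s)^k$. Hence
$$G_2:=\sum_{s\in S}P_s\sum_{|\gamma'|<k}\partial^{\gamma'}G_1(s)\,(z-s)^{\gamma'}$$
has the same derivatives of order less than $k$ as $G_1$ on $S$. By (5.7) and (5.5),
$$\|G_2\|\le\sigma^{-2qk}\varepsilon^{-k}(r/\varepsilon)^{\tau m}<c^m .$$
So $H:=G_1-G_2$ vanishes to order at least $k$ on $S$, while $\|H\|\le C_1\varepsilon^{-k}$ and $|H(x_0)|>c^m$.

We apply Lemma 5.2 to a multiple of $H$ of norm $1$. Every element of $J$ has absolute value at most $\delta$ at $x_0$, by the choice of $S$. Therefore
$$c^m<C_1\,\varepsilon^{-k}\,\delta^{\lfloor k/N\rfloor}.$$
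Taking $m$-th roots and letting $m\to\infty$ contradicts (5.4). This proves that $Z_\lambda$ is analytic.

As $X$ is irreducible, it remains to see that $Z_\lambda\ne X$. Cover $X$ by finitely many charts. By Lemma 2.6, each $w_u$ attains its maximum on the Shilov boundary of its chart, which is finite. Using the functions $u\in\mathcal F_M$ with $\max u\ge-1$, we find a fixed point $\xi$ at which $\sup_{u\in\mathcal F_M}u(\xi)$ stays bounded below as $M\to\infty$. Then $\nu(\xi)=0$. ∎

### Attenuation of singularities

As in the complex case [Dem92], we regularize in charts and glue by Richberg's method. The radius of the balls is chosen so small that convexity makes the local regularizations almost agree.

**Proposition 5.5.** *There is a semipositive form $\omega_0$ such that $\theta+\lambda\omega_0$ is nef outside $Z_\lambda$ for every rational $\lambda>0$.*

*Proof.* Choose finitely many charts $V_i$ and model functions $0\le\chi_i\le1$ supported in $V_i^\circ$, with $\max_i\chi_i=1$. Put $U_i:=\{\chi_i>0\}$. Let $p_i$ be the potentials. We may use the same $\varepsilon$ and $C_0$ for all charts. Let $A$ be a constant for which Lemma 5.1(c) holds on all $\overline{U_i}\cap\overline{U_j}$, and fix an integer $A'>3+3\log A$. We choose $\omega_0$ such that all $A'\chi_i$ are $\omega_0$-psh.

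Fix $\lambda$. For large rational $M$, let $r:=\exp(-M/2\lambda)$. Given $u\in\mathcal F_M$, write $w_i$ for the function $w_u$ on $V_i$. By Lemma 5.1(a), there is a model function $a_i$ on $V_i$ which is $\theta$-psh on $V_i^\circ$ and satisfies
$$w_i(\cdot,r)-p_i-\lambda\ \le\ a_i\ \le\ w_i(\cdot,r)-p_i .$$

Let $x\in\overline{U_i}\cap\overline{U_j}$. The following three facts hold once $M$ is large, independently of $x$ and $u$.

- We have $B_i(x,r)\subset B_j(x,Ar)$, and $p_i,p_j$ oscillate by at most $\lambda$ on these sets.
- On $V_i\cap V_j$, we have $w_i-p_i\le\max(u,\,C_0-M)\le\max(w_j-p_j,\,C_0-M)$.
- Since $w_j(x,\cdot)$ is convex in $\log r$ with values in $[-M,0]$, we have
$$w_j(x,Ar)-w_j(x,r)\le\frac{M\log A}{\log(\varepsilon/r)}\le3\lambda\log A .$$

Together, they give
$$a_i(x)\le\max\big(a_j(x)+(3+3\log A)\lambda,\ C_0+\lambda-M\big).\tag{5.8}$$
We may also assume $M>4(C_0+\lambda)$. We put $\psi_i:=a_i+A'\lambda\chi_i+3M/4$ and
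$$\psi(x):=\max\Big(0,\ \max_{i:\,x\in U_i}\psi_i(x)\Big).$$
If $x\in\partial U_i$, then $\chi_i(x)=0$, and there is $j$ with $\chi_j(x)=1$. By (5.8), we have $\psi_i<\max(\psi_j,0)$ at $x$, and hence near $x$. So near any point, $\psi$ is the maximum of $0$ and a fixed set of the $\psi_i$. It follows that $\psi$ is a $(\theta+\lambda\omega_0)$-admissible model function.

Now let $x_0\notin Z_\lambda$, and choose $j$ with $\chi_j(x_0)=1$. For large $M$, we have $\Phi(x_0,r)>\lambda\log r=-M/2$ in the chart $V_j$. We can therefore choose $u\in\mathcal F_M$ with $w_j(x_0,r)>-M/2$. Then $\psi(x_0)\ge M/4$, which is arbitrarily large. ∎

*Proof of Theorem 1.3.* Write the class as $[\theta]+\kappa$, with $\theta$ pseudoeffective and $\kappa$ Kähler. For small rational $\lambda>0$, the class $\kappa-\lambda[\omega_0]$ is Kähler. We conclude by Theorem 5.4 and Proposition 5.5. ∎

## 6. The Kähler cone

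In this section, $K$ has characteristic zero and $X$ is any Kähler space over $K$.

**6.1.** Reduced closed subspaces of $X$ are Kähler. So are blow-ups of $X$ along coherent ideals, as we may extend the ideal to a model and blow it up there. By Temkin [Tem12, §5], there is a composition of blow-ups $\mu:X'\to X$ with $X'$ smooth which is an isomorphism over the smooth locus. Thus $X'$ is Kähler.

### Main result

*Proof of Theorem 1.1.* It is clear that (1) implies (2) and (3). We prove that (2) implies (1) by induction on $\dim X$, the case of dimension zero being trivial. Let $\mathcal H$ be a very ample line bundle on the special fiber of a model $\mathscr X$, and let $\beta$ be its form.

*Step 1: positivity outside an analytic subset.* The class $\mu^*\alpha$ is nef, and it has positive degree on each positive-dimensional connected component of $X'$. By Theorem 1.2, it is big there. By Theorem 1.3, there is a rational class $\gamma'$ on $X'$ which is nef outside a nowhere dense closed analytic subset $Z'$, and such that $\mu^*\alpha-\gamma'$ is Kähler.

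The set $Z:=\mu(Z')\cup X_{\rm sing}$ is closed analytic, and $\dim Z<\dim X$. By induction, $\alpha|_Z$ is Kähler. By the openness in 2.3, we can find a rational class $\gamma$ close to $\alpha$ and a rational $\eta>0$ such that the three classes
$$\alpha-\gamma,\qquad\gamma|_Z,\qquad\mu^*(\gamma-\eta[\beta])-\gamma'$$
are Kähler. In particular, $\mu^*(\gamma-\eta[\beta])$ is nef outside $Z'$. By 2.3, it is enough to represent $\gamma$ by a semipositive form.

*Step 2: positivity near $Z$.* Model functions extend from $Z$ to $X$. So $\gamma$ has a representative $\theta$ whose restriction to $Z$ is semipositive. On a model where $\theta$ is determined, let $\mathscr Z$ be the closure of $Z$. Then $\theta$ is nef on $\mathscr Z_s$. Hence $\theta\ge0$ on the open neighbourhood $\Omega:=\operatorname{red}^{-1}(\mathscr Z_s)$ of $Z$.

*Step 3: gluing.* Let $\mathcal I$ be the coherent ideal of the closure of $Z$ in $\mathscr X$. Choose $a\ge1$ such that $(\mathcal I\otimes\tilde K)\otimes\mathcal H^{\otimes a}$ is globally generated. For non-zero $\varpi\in K^\circ$, let $D$ be the exceptional divisor of the blow-up of $\mathcal I+(\varpi)$. The line bundle $\mathcal O(-D)$ is a quotient of the pull-back of $\mathcal I\oplus\mathcal O$, so $\mathcal H^{\otimes a}(-D)$ is nef on the special fiber. Letting $\varpi\to0$, we see that
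$$\ell:=\tfrac\eta a\log|\mathcal I|$$
is locally an $\eta\beta$-psh model function on $X\setminus Z$. It is continuous on $X$ with values in $[-\infty,0]$, and it equals $-\infty$ exactly on $Z$.

Choose a rational $c>0$ with $\{\ell\le-c\}\subset\Omega$. The set $\mu^{-1}\{\ell\ge-c\}$ is compact and disjoint from $Z'$. Taking a finite maximum, we find a $\mu^*(\theta-\eta\beta)$-admissible function $\psi$ on $X'$ which is positive on this set. We view $\psi$ as a bounded function on $X\setminus Z$ and put
$$\varphi:=\max(\psi+\ell+c,\ 0).$$
This function vanishes near $Z$, so it extends to a model function on $X$.

We claim that $\varphi$ is $\theta$-psh. By 2.2, it is enough to check that each term of the maximum is $\theta$-psh at every point $x$ where it attains the maximum.

- If the first term attains it, then $\psi(x)>0$. Indeed, $\psi(x)=0$ would give $\ell(x)\ge-c$, contrary to the choice of $\psi$. Hence $\theta+dd^c(\psi+\ell)=(\theta-\eta\beta)_\psi+(\eta\beta)_\ell\ge0$ at $x$.
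- If the second term attains it, then $\ell(x)\le-c$. Hence $x\in\Omega$, and $\theta\ge0$ at $x$.

Thus $\theta_\varphi$ is a semipositive representative of $\gamma$, which proves (1).

*Step 4: the remaining assertions.* For any $\alpha$, let $t_0:=\inf\{t\ge0\mid\alpha+t\omega\text{ is Kähler}\}$. The class $\alpha+t_0\omega$ is nef. If (3) holds, then it is Kähler by what we have just shown. Openness forces $t_0=0$, and so (1) holds.

A nef class clearly satisfies the inequalities in the last assertion. Conversely, assume that they hold and that $t_0>0$. For a subvariety $Y$ of dimension $d$, put $P(t):=(\alpha+t\omega)^d\cdot Y$. For $t>t_0$, we have
$$P(t)-\tfrac tdP'(t)=\alpha\cdot(\alpha+t\omega)^{d-1}\cdot Y\ge0 .$$
So $P(t)/t^d$ is non-increasing, and $P(t_0)\ge t_0^d\,(\omega^d\cdot Y)>0$. Hence $\alpha+t_0\omega$ is Kähler, which contradicts openness. We conclude that $t_0=0$, *i.e.* that $\alpha$ is nef. ∎

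### Spaces without subvarieties

When $X$ has no proper subvarieties, positivity is decided by the volume alone. In particular, all multipoint Seshadri constants are maximal, whatever their values on the special fiber of a given model.

**Corollary 6.2.** *Let $X$ be smooth and connected of dimension $n\ge2$, with no subvariety other than $X$. Let $\omega$ be a Kähler class.*

- *(a) A class $\alpha$ is Kähler if and only if $(\alpha+t\omega)^n>0$ for all $t\ge0$.*
- *(b) Let $\mu:X'\to X$ be the blow-up of finitely many distinct points of $X(K)$, with exceptional divisors $E_i$, and let $a_i>0$. Then $\mu^*\omega-\sum a_i[E_i]$ is Kähler if and only if $\sum a_i^n<\omega^n$.*

Here $[E_i]$ is the class of any formal model of $\mathcal O(E_i)$.

*Proof.* Part (a) is a special case of Theorem 1.1. For (b), note that any form on $X$ vanishes near a point of $X(K)$, and that $[E_i]$ has a representative supported over an arbitrarily small polydisc around the $i$-th point. By locality, degrees are computed as on a projective variety, so
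$$\Big(\mu^*\omega-\sum a_i[E_i]\Big)^n=\omega^n-\sum a_i^n .$$
All other subvarieties of $X'$ lie in some $E_i\simeq\mathbb P^{n-1}$, where the class is $a_i$ times the hyperplane class. By the construction in 6.1, $\omega':=\mu^*\omega-\eta\sum[E_i]$ is Kähler for small $\eta>0$. The set of positive tuples with $\sum a_i^n<\omega^n$ is convex, so condition (3) of Theorem 1.1 holds for each of them with respect to $\omega'$. The converse is clear. ∎
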